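\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,slashed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\Nd}{\slashed\nabla}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\chih}{\hat\chi}
\newcommand{\chib}{\underline\chi}
\newcommand{\etab}{\underline\eta}
\newcommand{\omb}{\underline\omega}
\newcommand{\ab}{\underline\alpha}
\newcommand{\Db}{\underline D}
\newcommand{\bg}{\mathbf g}
\newcommand{\R}{\mathbb R}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Fcal}{\mathcal F}
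\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\Rpi}{\mathcal R_\pi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A short proof of gluing to extremal Kerr]{A short proof of characteristic gluing\\ to extremal Kerr horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Czimek recently proved that a Boyer--Lindquist sphere outside a Kerr black hole can be glued in vacuum, along one outgoing null hypersurface and with all $C^2$ sphere data matched, to the horizon of a sufficiently massive extremal Kerr black hole. We give a short self-contained proof. Three shear pulses around a metric without Killing fields prescribe the torsion exactly. The implicit function theorem then matches the transversal data, and a high-frequency wave near the equator gives the horizon the correct time orientation.

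The argument applies to every sphere of positive outgoing expansion, requires only that its area be less than that of the horizon, and produces smooth null data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}
The subject of this paper is the gluing theorem of Czimek \cite{Cz}, on which his counterexample to the third law of black hole thermodynamics in vacuum rests. We prove it again by a much shorter argument (Theorem~\ref{thm:A}). The new proof also improves the statement in three ways.
\begin{itemize}
\item \emph{The initial sphere is arbitrary.} It may lie in any smooth vacuum spacetime, provided that its outgoing expansion is positive.
\item \emph{The mass threshold is sharp.} The final horizon need only have larger area than the initial sphere.
\item \emph{The null data are smooth.} In \cite{Cz} their angular regularity is finite.
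\end{itemize}
We use no result of \cite{Cz}, although we keep several of its ideas; these are listed in Section~\ref{sec:strategy}. Our inputs are the null structure and Bianchi equations, linear elliptic theory on the sphere, Moser's theorem on area forms \cite{Moser}, and Luk's local existence theorem \cite{Luk}.

\subsection{Characteristic gluing}
A sphere of a double null foliation $(u,v)$ of a vacuum spacetime carries the \emph{sphere data}
\begin{equation}\label{eq:x}
 x=(\Omega,\slashed g,\Omega\tr\chi,\chih,\Omega\tr\chib,\hat{\chib},\eta,\omega,D\omega,\omb,\Db\omb,\alpha,\ab)
\end{equation}
of \cite[Definition~2.4]{ACR}, which fix the spacetime metric to second order. To glue two spheres is to find a solution $x(v)$ of the null structure and Bianchi equations along an outgoing null hypersurface which has their data as its end values.

\smallskip
\emph{Perturbative gluing.} Near Minkowski space, Aretakis, Czimek and Rodnianski \cite{ACR} solved this problem up to ten charges. Czimek and Rodnianski \cite{CR} showed how to change these charges with high-frequency data.

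\smallskip
\emph{Gluing to black hole horizons.} Kehle and Unger \cite{KU22} glued Schwarzschild spheres to extremal Reissner--Nordstr\"om horizons by means of a charged scalar field, and so disproved the third law for that model. The exact parameter range for this gluing was found by Lee \cite{Lee}. In vacuum, Kehle and Unger \cite{KU} reached very slowly rotating Kerr horizons and conjectured that every spin $|a|\le M$ can be reached. Crump, Gadioux, Reall and Santos \cite{CGRS} constructed extremal examples numerically in five dimensions. The extremal case of the conjecture in four dimensions is the theorem of \cite{Cz}, and we know of no other proof.

\subsection{Main result}
Let $\Hcal_M$ be the future event horizon of the Kerr solution with $a=M$. In ingoing coordinates $(v_K,r,\vartheta,\varphi_K)$ it is $\{r=M\}$, with Killing generator $\xi=\partial_{v_K}+\frac1{2M}\partial_{\varphi_K}$. We label its generators by $z=\cos\vartheta$ and $\varphi=\varphi_K-v_K/2M$, and write $\Rpi$ for the half-turn $\varphi\mapsto\varphi+\pi$.

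\begin{maintheorem}\label{thm:A}
Let $S_1=\{u=0,\ v=v_1\}$ be a sphere of a smooth local double null foliation of a smooth vacuum spacetime. Suppose that its outgoing expansion is positive, and let $8\pi M^2>|S_1|$. Then the null structure and Bianchi equations have a solution $x(v)$, $v\in[v_1,v_3]$, along an outgoing null hypersurface, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Start.} Near $v_1$, $x(v)$ coincides with the data of the given foliation on $\{u=0\}$.
\item \emph{End.} Near $v_3$, $x(v)$ coincides with the data of the cuts $\{v_K=v\}$ of $\Hcal_M$, with generator $\xi$, for a suitable choice of the transversal coordinate $u$ in Kerr.
\item \emph{Symmetry.} If the given foliation is preserved by an isometry acting on $S_1\cong S^2$ as $\Rpi$, then $x(v)$ is $\Rpi$-invariant.
\item \emph{Regularity.} The data are $C^\infty$ in $v$ and in the angles.
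\end{enumerate}
These data are induced by a vacuum metric on a two-sided neighbourhood of the hypersurface. This metric is $C^2$, and it is $C^\infty$ up to the hypersurface from either side.
\end{maintheorem}

The generators identify $S_1$ with the final sphere. In the proof this identification can be any diffeomorphism (equivariant, in case (iii)) under which the area form of $S_1$ is pointwise smaller than the area form $2M^2dz\,d\varphi$ of the horizon. One exists by Moser's theorem: two area forms of equal total area on $S^2$ differ by a diffeomorphism, which can be taken to commute with $\Rpi$ if both are invariant. The area hypothesis is necessary, since Raychaudhuri's equation forbids negative expansion before the horizon is reached.

Theorem~\ref{thm:A} contains the main theorem of \cite[Section~1.3]{Cz}. There $S_1$ is a Boyer--Lindquist sphere of radius $r_1>r_+$ in a Kerr solution with $|a_1|\le M_1$, the foliation is axisymmetric, and $M$ is large. The squared area element of such spheres is
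\[
 (r^2+a_1^2)^2-a_1^2(r^2-2M_1r+a_1^2)(1-z^2).
\]
It has positive $r$-derivative, so the expansion is positive. If $2M^2>r_1^2+a_1^2$, we may even identify the two spheres through their coordinates, as is done in \cite{Cz}. The failure of the third law is deduced from the case $a_1=0$ in \cite[Section~13]{Cz}. That deduction applies unchanged, and we do not repeat it.

\subsection{The difficulties}
\emph{The intrinsic data.} The metric, the expansion and the torsion must take their horizon values exactly. The torsion carries the angular momentum, which axisymmetric data cannot change.

\emph{The transversal data.} The incoming second fundamental form and curvature are determined by transport from $S_1$. They are large, and they must also be matched exactly.

\emph{The time orientation.} A boost factor $c$ at the final sphere is one of the unknowns. Only $c>0$ describes the future event horizon.

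\subsection{Strategy of the proof}\label{sec:strategy}
The hypersurface consists of a \emph{bridge}, a \emph{collar} and a piece of $\Hcal_M$.
\begin{enumerate}[label=\textup{Step~\arabic*.},leftmargin=4.2em]
\item \emph{The bridge} (Section~\ref{sec:bridge}). A pulse of fixed polarisation $T$ on an expanding cone changes the torsion by a combination of $\Div T$ and $d|T|^2$. If the cone is built on a metric without Killing fields, three pulses produce any one-form, by an explicit formula. This replaces the spin pulses, the cancellation of memories and the controller of \cite[Sections~5--7]{Cz}.
\item \emph{The collar} (Section~\ref{sec:linear}). We integrate backwards from the horizon with a small seed. The linearised map to the transversal data is invertible. The reason is a Teukolsky--Starobinsky identity, which we read off from the Bianchi equations and invert by one integration by parts. This replaces the mode-by-mode calculus of \cite[Section~9]{Cz}.
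\item \emph{The sign} (Section~\ref{sec:sign}). The sign of $c$ is decided by a second variation. For diagonal metrics we compute it by completing two squares. For a wave of high frequency near the equator, its leading term is negative.
\item \emph{The matching} (Section~\ref{sec:matching}). Traversing the collar at a small constant speed $\delta$ multiplies the transversal errors from the bridge by $\delta$ and $\delta^2$. The matching equation is smooth at $\delta=0$, so the implicit function theorem applies. This replaces the neck and the uniform estimates of \cite[Sections~8 and~10]{Cz}.
\end{enumerate}

\emph{Origin of the ideas.} The following come from \cite{Cz}: prescribing the area and solving for the non-affinity; focusing backwards from the horizon; a chart of horizon cuts that is smooth through $c=0$; the use of two moments of the seed and of a Teukolsky--Starobinsky identity; the weighted functional whose second variation gives the sign; and the final choice of gauge.

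Constant boosts are used for gluing in \cite{KU22,KU}, and Lee \cite{Lee} spreads corrective pulses over a long affine interval. Step~1 uses the decomposition of Berger and Ebin \cite{BE}. The identity in Step~2 is a form of the one in \cite{TP}; see \cite{AAB} for a covariant version and \cite{Wald} for its classical use to prove injectivity. Our weight is the function found in \cite{DL} on a general extremal horizon. The wave in Step~3 lives in the ergoregion of the near-horizon geometry \cite{BH}, and is in the spirit of \cite{CR}. Smoothness is obtained by the parameter trick of \cite{EM,Ang}.

\subsection{Outline}
Sections~\ref{sec:null} and~\ref{sec:kerr} record the equations and the horizon data. Sections~\ref{sec:bridge}--\ref{sec:matching} contain the four steps, and Section~\ref{sec:spacetime} builds the spacetime. By scaling and translating we take $M=1$ and $v_1=0$. All auxiliary choices are made $\Rpi$-invariant whenever the initial data are. We fix a Sobolev index $s\ge8$.

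\subsection{Use of AI tools}
This paper was written by the language model Claude (Anthropic). No numerical or computer algebra calculation enters the proof.

\section{The constraint hierarchy on a null hypersurface}\label{sec:null}

\subsection{Conventions}
Consider a null hypersurface with cuts $\{v\}\times S^2$ and generator $L=\partial_v$, and write $D=\partial_v$. Let $g$ be the metric of a cut, with connection $\Nd$ and Gauss curvature $K$. Let $n$ be the null normal of the cuts with $\bg(L,n)=-1$. For $X,Y$ tangent to a cut, define
\begin{gather*}
 \nabla_LL=\kappa L,\qquad \nabla_XL=\chi(X,\cdot)^\sharp+\etab(X)L,\\
 N(X,Y)=\bg(\nabla_Xn,Y),\qquad A(X,Y)=\mathbf R(X,n,Y,n).
\end{gather*}
In the notation of \eqref{eq:x}, the quantities $g,\chi,\kappa,\etab,N,A$ are
\begin{equation}\label{eq:dict}
 \slashed g,\qquad \Omega\chi,\qquad 2\omega,\qquad 2\,d\log\Omega-\eta,\qquad \tfrac12\Omega^{-1}\chib,\qquad \tfrac14\Omega^{-2}\ab .
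\end{equation}
We have $Dg=2\chi$. Write $g=\phi^2\gamma$, where $\gamma$ has the area form $d\mu_H:=2\,dz\,d\varphi$. Then
\[
 \tr\chi=2D\phi/\phi,\qquad e:=\tfrac12|\chih|^2=\tfrac18\tr\big((\gamma^{-1}D\gamma)^2\big).
\]
Our identification of $S_1$ with $S^2$ is such that $\phi<1$ on $S_1$. For a $\gamma$-tracefree symmetric tensor $T$ we write $\gamma\exp(T)$ for the metric $\gamma(\cdot,\exp(\gamma^{-1}T)\,\cdot)$. It has the same area form as $\gamma$.

\subsection{Spin-weighted components}
Let $m$ be a complex null vector tangent to the cuts, with $g(m,\bar m)=1$, such that $\nabla_Lm$ has no tangential part. A component $T(m,\dots,m)$ with $j$ entries has spin weight $j$, and $T(\bar m,\dots,\bar m)$ has spin weight $-j$. The operators $\eth$ and $\eth'$ give the same component of $\Nd_mT$ and $\Nd_{\bar m}T$. They act between globally defined line bundles and can be integrated by parts. On positive spin weight $\eth'$ is injective, because the sphere has no nonzero holomorphic differentials. We use the Newman--Penrose quantities \cite{NP}, writing $\varpi$ for their $\pi$:
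\begin{gather*}
 \rho=-\tfrac12\tr\chi,\qquad \sigma=-\chi(m,m),\qquad \varpi=\etab(\bar m),\\
 \mu=\tfrac12\tr N,\qquad \lambda=N(\bar m,\bar m),\qquad \Psi_4=A(\bar m,\bar m).
\end{gather*}
On spin weight $j$, the standard commutators are
\begin{equation}\label{eq:comm}
 [\eth',\eth]=jK,\qquad [D,\eth']=\rho\,\eth'+\bar\sigma\,\eth+j(\eth\bar\sigma-\eth'\rho).
\end{equation}

\subsection{The hierarchy}
The vacuum equations along the hypersurface are \cite{Chr,NP}
\begin{align}
 D^2\phi&=\kappa D\phi-e\phi,\label{eq:Ray}\\
 D(\phi^2\etab)&=\phi^2\big(-\Div\chih+\tfrac12d\tr\chi+d\kappa\big),\label{eq:tors}\\
 D\mu&=(2\rho-\kappa)\mu+\tfrac12\big(\Div\etab+|\etab|^2-K\big),\label{eq:mu}\\
 D\lambda&=(\rho-\kappa)\lambda+\bar\sigma\mu+\eth'\varpi+\varpi^2,\label{eq:lambda}\\
 D\Psi_4&=(\rho-2\kappa)\Psi_4+(\eth'+5\varpi)\Psi_3-3\Psi_2\lambda.\label{eq:Psi4}
\end{align}
Here $\Psi_2$ and $\Psi_3$ are given by the Gauss and Codazzi equations,
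\begin{equation}\label{eq:GC}
 \Psi_2=-\tfrac12K-i\Im\eth\varpi+\rho\mu-\sigma\lambda,\qquad
 \Psi_3=(\eth'+\varpi)\mu-(\eth+\bar\varpi)\lambda .
\end{equation}
We call \eqref{eq:Ray}--\eqref{eq:Psi4} the \emph{hierarchy}.

Suppose that $\gamma$ and $\kappa$ are given smooth paths in $H^s$. Taken in order, the equations are linear ordinary differential equations for
\[
 (\phi,D\phi)\in H^s\times H^s,\qquad \etab\in H^{s-1},\qquad N\in H^{s-2},\qquad A\in H^{s-4},
\]
in which the unknown is acted on only by multiplication. So they can be solved from any cut, in either direction, as long as $\phi>0$. The solution depends smoothly on $v$, on its initial values, and on any parameters on which $\gamma$ and $\kappa$ depend smoothly. Where $D\phi>0$ we may instead prescribe $\gamma$ and $\phi$, and satisfy \eqref{eq:Ray} by setting
\begin{equation}\label{eq:kappa}
 \kappa=(D^2\phi+e\phi)/D\phi .
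\end{equation}
The following remark will be used to construct increasing functions.

\begin{lemma}\label{lem:join}
Let $f_\pm(v,\cdot)$ be smooth functions on $S^2$, defined for $v$ near $v_\pm$, where $v_-<v_+$. If $Df_\pm>0$ and $f_-(v_-)<f_+(v_+)$, then there is a smooth $f$ on $[v_-,v_+]\times S^2$ with $Df>0$ and $f=f_\pm$ near $v_\pm$.
\end{lemma}
\begin{proof}
Take cutoffs $\theta_\pm(v)\in[0,1]$ equal to $1$ near $v_\pm$, and put $Df=\theta_-Df_-+\theta_+Df_++(1-\theta_--\theta_+)f_0$. The two end values determine the function $f_0$ on $S^2$. It is positive if the supports of $\theta_\pm$ are short.
\end{proof}

\section{The extremal horizon and its cuts}\label{sec:kerr}

\subsection{The data on a coordinate cut}
Put
\[
 w=1+z^2,\qquad h_H=2(1-z^2)/w,\qquad \zeta=1+iz .
\]
In the coordinates $(v_K,r,z,\varphi)$ the extremal Kerr metric has $\bg(\xi,\xi)=O((r-1)^2)$. At $r=1$ it has $\bg(\xi,\partial_r)=w/2$ and $\partial_r\bg(\xi,\partial_\varphi)=h_H$, and the area element of the coordinate spheres has logarithmic $r$-derivative $1$. With $L=\xi$ we therefore have $\kappa=0$, $\chi=0$, $w\etab=d\xi^\flat(\cdot,\partial_r)$ and $n(r)=-2/w$. The data of the cuts $\{v_K=\text{const}\}$ are
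\begin{equation}\label{eq:Hdata}
 g_H=2\big(h_H^{-1}dz^2+h_H\,d\varphi^2\big),\qquad \etab_H=\frac{z\,dz-h_H\,d\varphi}{w},\qquad \tr N_H=-\frac2w .
\end{equation}
In particular $\phi=1$, and
\begin{equation}\label{eq:weight}
 dw-2w\etab_H=g_H(\partial_\varphi,\cdot).
\end{equation}
All data are independent of $v_K$. Hence the sources in \eqref{eq:mu} and \eqref{eq:lambda} vanish:
\begin{equation}\label{eq:NH}
 \eth\varpi+|\varpi|^2+\Psi_2=0,\qquad \eth'\varpi+\varpi^2=0 .
\end{equation}
In the frame $m=\frac12(h_H^{1/2}\partial_z+ih_H^{-1/2}\partial_\varphi)$ we find $\varpi=\eth'z/(z-i)$. Inserting this in \eqref{eq:NH}, with $\eth\varpi=\frac14\partial_z\big(h_H/(z-i)\big)$, gives
\begin{equation}\label{eq:zeta}
 \varpi=\frac{\eth'\zeta}\zeta,\qquad \eth'^2\zeta=0,\qquad \Psi_2=-\zeta^{-3},\qquad
 (\eth\zeta)\,\bar m-(\eth'\zeta)\,m=\tfrac12\partial_\varphi .
\end{equation}

\subsection{Other cuts and boosts}
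For $c\in\R$ and a function $G$ on $S^2$, define a symmetric tensor $\Ncal(c,G)$ and a tracefree symmetric tensor $\Acal(c,G)$ by
\begin{equation}\label{eq:target}
\begin{aligned}
 \Ncal(c,G)&=cN_H+\Nd^2G+\etab_H\otimes dG+dG\otimes\etab_H,\\
 \Acal(c,G)(\bar m,\bar m)&=c^2\Psi_4+4c\,\Psi_3\,\eth'G+6\Psi_2(\eth'G)^2 .
\end{aligned}
\end{equation}
The coefficients are those of a coordinate cut. Thus $\Ncal$ is linear and $\Acal$ is quadratic in $(c,G)$.

\begin{lemma}\label{lem:cuts}
Let $c>0$. On each cut $\{v_K=G/c+\mathrm{const}\}$ with $L=\xi/c$ we have $g=g_H$, $\chi=0$, $\kappa=0$, $\etab=\etab_H$, $N=\Ncal(c,G)$ and $A=\Acal(c,G)$.
\end{lemma}
\begin{proof}
Dividing $L$ by $c$ multiplies $N$ by $c$ and $A$ by $c^2$, so we may take $c=1$. Let $X,Y$ be $\xi$-invariant fields tangent to the coordinate cuts. Then
\[
 \nabla_XY=\Nd_XY+N_H(X,Y)\xi,\qquad \nabla_X\xi=\nabla_\xi X=\etab_H(X)\xi,\qquad \nabla_\xi\xi=0 .
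\]
The new cut has tangent fields $\tilde X=X+(XG)\xi$. These formulas give $\nabla_{\tilde X}\xi=\etab_H(X)\xi$ and $\nabla_{\tilde X}\tilde Y=\widetilde{\Nd_XY}+\Ncal(1,G)(X,Y)\xi$, which proves all claims but the last.

The two frames differ by the null rotation $\bar m\mapsto\bar m+b\xi$ with $b=\eth'G$. It replaces $\Psi_4$ by $\Psi_4+4b\Psi_3+6b^2\Psi_2+4b^3\Psi_1+b^4\Psi_0$. Finally $\Psi_0=\Psi_1=0$, since $\chi$ vanishes identically.
\end{proof}

On the horizon, \eqref{eq:Psi4} reads $DA=\Bcal N$, where
\begin{equation}\label{eq:B}
 (\Bcal N)(\bar m,\bar m):=(\eth'+5\varpi)\big[(\eth'+\varpi)\mu-(\eth+\bar\varpi)\lambda\big]-3\Psi_2\lambda .
\end{equation}
The data in Lemma~\ref{lem:cuts} do not depend on the constant, so $DA=0$ for them. By linearity,
\begin{equation}\label{eq:BN}
 \Bcal\Ncal(c,G)=0\qquad\text{for all }c,G .
\end{equation}
We also have $\tr\Ncal=-2c/w+\Delta G+2\etab_H\cdot dG$. Integrate against $w$, and use \eqref{eq:weight} and $\Div\partial_\varphi=0$. This gives
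\begin{equation}\label{eq:traceN}
 \int w\tr\Ncal(c,G)\,d\mu_H=-16\pi c .
\end{equation}

\section{The bridge: prescribing the intrinsic data}\label{sec:bridge}

\subsection{The statement}
Let $y_H=(1,0,\etab_H)$, and let $\Ycal=H^{s-2}(\Sym^2)\times H^{s-4}(\Sym^2_0)$. Here $\Sym_0^2$ is the bundle of $g_H$-tracefree symmetric tensors.

\begin{proposition}\label{prop:bridge}
For every $y$ near $y_H$ in $H^s\times H^s\times H^{s-1}$ there is a solution of the hierarchy on $[0,3]$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item near $v=0$ it is the given solution through $S_1$;
\item near $v=3$ it has $\gamma=g_H$ and $\kappa=0$, and $(\phi,D\phi,\etab)(3)=y$;
\item the values $(N_b(y),A_b(y))\in\Ycal$ of $(N,A)$ at $v=3$ depend smoothly on $y$.
\end{enumerate}
The solution is smooth if $y$ is smooth. It is $\Rpi$-invariant if $y$ and the initial data are.
\end{proposition}

\subsection{Three pulses}
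We need two auxiliary objects. The first is an $\Rpi$-invariant metric $g_*$ with area form $d\mu_H$ and no nonzero Killing field. Take a triaxial ellipsoid of area $8\pi$ and apply Moser's theorem. Its Gauss curvature has exactly six critical points. A Killing field vanishes at all of them, whereas a nonzero Killing field on a sphere has at most two zeros.

The second is, for a given $\Rpi$-invariant metric, a pair of invariant tracefree tensors $E_1,E_2$ with $|E_1|^2+|E_2|^2=1$. Let $X_1+iX_2=\sqrt{1-z^2}\,e^{i\varphi}$. The tracefree parts of $dX_1^2$ and $dX_2^2$ have no common zero, and we normalise them.

Fix $r_-,r_+$ with $\max_{S_1}\phi<r_-<r_+<1$. For the rest of this section $I=[r_-,r_+]$. On the cone $g=v^2g_*$ over $I$, formula \eqref{eq:kappa} gives $\kappa=0$, and $v^2\etab$ is constant.

\begin{lemma}\label{lem:pulse}
Let $b$ be a smooth function supported in the interior of $I$, and let $T$ be a $g_*$-tracefree symmetric tensor. For $g=v^2g_*\exp(b(v)T)$, with $\kappa$ given by \eqref{eq:kappa}, the change of $v^2\etab$ over $I$ is
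\[
 \ell_1(b)\Div_*T+\ell_2(b)\,d|T|^2,\qquad \ell_1(b)=\int vb\,dv,\quad \ell_2(b)=\frac18\int v\big((vb)'\big)^2dv .
\]
Here the divergence and the norm are those of $g_*$.
\end{lemma}
\begin{proof}
As an endomorphism, $\chih=\frac12b'T$. Also $\tr\chi=2/v$ and $\kappa=\frac18vb'^2|T|^2$. The area forms of $g$ and $g_*$ have a ratio that is constant on each cut, so
\begin{equation}\label{eq:div}
 (\Div\chih)_j=\Nd^*_i\chih^i{}_j-\tfrac12\tr\big(\chih\,g^{-1}\Nd^*_jg\big).
\end{equation}
Since $T$ commutes with $\exp(bT)$, we have $\tr(Tg^{-1}\Nd^*g)=b\tr(T\Nd^*T)=\frac12b\,d|T|^2$. Hence \eqref{eq:tors} becomes
\[
 D(v^2\etab)=-\tfrac12v^2b'\Div_*T+\tfrac18\big(v^2bb'+v^3b'^2\big)\,d|T|^2 .
\]
Now integrate by parts in $v$.
\end{proof}

\begin{lemma}\label{lem:three}
Three pulses with disjoint supports can change $v^2\etab$ by any one-form $Z\in H^{s-1}$. Their tensors lie in $H^s$, and near any given $Z$ they can be chosen to depend smoothly on $Z$.
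\end{lemma}
\begin{proof}
Choose $b_0,b_1,b_2$ with disjoint supports such that $\ell_1(b_0)=1$, and $\ell_1(b_j)=0$, $\ell_2(b_j)=1$ for $j=1,2$. The operator $X\mapsto\Div_*\Lie_Xg_*$ is elliptic and self-adjoint, and its kernel consists of the Killing fields. It is therefore an isomorphism $H^{s+1}\to H^{s-1}$. Solve $\Div_*\Lie_Xg_*=Z$ and write $\Lie_Xg_*=T_0+fg_*$ with $T_0$ tracefree. Then $Z=\Div_*T_0+df$. With a large constant $C$, put
\[
 T_j=\big(C+f-\ell_2(b_0)|T_0|^2\big)^{1/2}E_j,\qquad j=1,2 .
\]
By Lemma~\ref{lem:pulse}, the pulses $(b_j,T_j)$, $j=0,1,2$, together produce
\[
 \Div_*T_0+\ell_2(b_0)\,d|T_0|^2+d\big(C+f-\ell_2(b_0)|T_0|^2\big)=Z.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bridge}}
\emph{Focusing.} On $[2,3]$ put $\gamma=g_H\exp(a_1(v)E_1+a_2(v)E_2)$. Here $E_1,E_2$ are formed with $g_H$, and $a_1,a_2$ are small nonzero bump functions with disjoint supports in $(\frac52,3)$. Then $e$ does not vanish identically on any generator. Let $\phi_y$ solve $D^2\phi=-e\phi$ on $[2,3]$, with the values of $(\phi,D\phi)$ at $v=3$ given by $y$. For small bumps, $\phi_{y_H}>r_+$. Moreover $D\phi_{y_H}(v)=\int_v^3e\phi_{y_H}>0$ for $v\le\frac52$.

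\emph{Interpolation.} Extend $\gamma$ and $\phi_{y_H}$ smoothly to $[0,3]$ so that they equal the given data near $v=0$, equal $g_*$ and $v$ on $I$, and satisfy $D\phi_{y_H}>0$ on $[0,\frac52]$. For $\phi_{y_H}$ this is Lemma~\ref{lem:join}, applied twice. For $\gamma$, use convex combinations and renormalise the area form.

Let $\theta(v)$ be a cutoff which vanishes for $v\le\frac{17}8$ and equals $1$ for $v\ge\frac94$, and put
\[
 \phi=\phi_{y_H}+\theta\,(\phi_y-\phi_{y_H}).
\]
For $y$ near $y_H$ we have $\phi>0$, and $D\phi>0$ on $[0,\frac52]$. Define $\kappa$ there by \eqref{eq:kappa}. It is the given non-affinity near $v=0$ and vanishes on $[\frac94,\frac52]$. We extend it by zero, and then \eqref{eq:Ray} holds on $[0,3]$.

\emph{The torsion.} Integrate \eqref{eq:tors} from $S_1$. Let $Z(y)\in H^{s-1}$ be the desired value of $\phi^2\etab$ at $v=3$ minus the value obtained. Insert into $I$ the pulses of Lemma~\ref{lem:three} for $Z(y)$. Outside $I$ they change neither $g$ nor $\kappa$, and the right side of \eqref{eq:tors} does not contain $\etab$. So they change $\phi^2\etab$ at $v=3$ by exactly $Z(y)$, which proves (b).

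Finally, integrate \eqref{eq:mu}--\eqref{eq:Psi4} from $S_1$. Every step depends smoothly on $y$ and preserves smoothness and invariance. \qed

\section{The collar and its linearisation}\label{sec:linear}

\subsection{Set-up}
The collar has its own parameter $V\in[0,1]$. In this section and the next, $D=\partial_V$. A \emph{seed} is a smooth path $k(V)$ in $H^s(\Sym^2_0)$ with compact support in $(0,1)$. For small $k$ we put $\kappa=0$ and $\gamma=g_H\exp(k)$, and solve the hierarchy backwards from
\begin{equation}\label{eq:terminal}
 (\phi,D\phi,\etab)(1)=y_H,\qquad (N,A)(1)=\big(\Ncal(c,G),\Acal(c,G)\big).
\end{equation}
Let $\Jcal(k,c,G)\in\Ycal$ be the value of $(N,A)$ at $V=0$.

By \eqref{eq:NH}, the solution for $(k,c,G)=0$ is $g=g_H$, $\etab=\etab_H$, $N=A=0$. We linearise there. As $e$ is quadratic in $k$, we have to first order
\begin{equation}\label{eq:first}
 \phi=1,\qquad \etab=\etab_H-\tfrac12\Div k,\qquad DN=Ek,\qquad DA=\Bcal N .
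\end{equation}
Here $E$ is the second order operator on $S^2$ obtained by linearising the sources of \eqref{eq:mu} and \eqref{eq:lambda}; we shall not need a formula for it. At first order $A(1)=0$. Integrating \eqref{eq:first} and using \eqref{eq:BN}, we get
\begin{equation}\label{eq:dJ}
 d\Jcal_0(k,c,G)=\big(\Ncal(c,G)-Ek_0,\ \Bcal Ek_1\big),\qquad k_j:=\int_0^1V^jk\,dV .
\end{equation}
Let $\Xcal$ be the space of all $(k_0,k_1,c,G)\in H^s(\Sym^2_0)^2\times\R\times H^s$ with $\int G\,d\mu_H=0$.

\begin{proposition}\label{prop:iso}
The right side of \eqref{eq:dJ} defines an isomorphism $\Xcal\to\Ycal$.
\end{proposition}

\subsection{The Teukolsky--Starobinsky identity}
For $\psi$ of spin weight $2$ on the horizon cut, let
\[
 \Pcal_\pm\psi=\zeta^2\eth'^4(\zeta^2\psi)\pm\tfrac32\Lie\bar\psi ,
\]
where $\Lie$ is the Lie derivative along $\partial_\varphi$.

\begin{lemma}\label{lem:TS}
For every tracefree $k$ we have $(\Bcal Ek)(\bar m,\bar m)=-\frac12\zeta^{-4}\,\Pcal_+\big(k(m,m)\big)$.
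\end{lemma}
\begin{proof}
Consider a smooth seed $k(V)$, with $(c,G)=0$, and discard all terms of second order in $k$. Then $D^3A=\Bcal E\,Dk$ and $\sigma=-\frac12Dk(m,m)$. So we must show that $\zeta^4D^3\Psi_4=\Pcal_+\sigma$.

We have $\rho=0$, and $\sigma,\mu,\lambda,\Psi_3$ are of first order. With $\eth$, $\varpi$ and $\Psi_2$ taken on the perturbed cuts,
\[
 D\mu=\eth\varpi+|\varpi|^2+\Psi_2,\qquad D\lambda=\eth'\varpi+\varpi^2 .
\]
We also have the Bianchi identities
\[
 D\Psi_2=\eth'^2\sigma,\qquad D\Psi_3=(\eth'+3\varpi)\Psi_2 ,
\]
which follow from \eqref{eq:GC}. Indeed, $DK=\Div\Div\chih=-2\Re\eth'^2\sigma$, and the curl of $D\etab=-\Div\chih$ gives $D\Im\eth\varpi=-\Im\eth'^2\sigma$. This proves the first identity. For the second,
\[
 D\Psi_3=(\eth'+\varpi)D\mu-(\eth+\bar\varpi)D\lambda
 =(\eth'+\varpi)\Psi_2+[\eth',\eth]\varpi-2i\varpi\Im\eth\varpi ,
\]
and the last two terms add up to $2\varpi\Psi_2$ by \eqref{eq:comm}.

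Differentiate the equations for $\lambda$ and $\Psi_3$ once more, using \eqref{eq:comm}:
\begin{align*}
 D^2\lambda&=(\eth'+2\varpi)D\varpi+\bar\sigma\,\eth\varpi-\varpi\,\eth\bar\sigma,\\
 D^2\Psi_3&=(\eth'+3\varpi)\eth'^2\sigma+3\Psi_2D\varpi+\bar\sigma\,\eth\Psi_2 .
\end{align*}
All coefficients may now be given their horizon values \eqref{eq:zeta}, so that $\eth'+j\varpi=\zeta^{-j}\eth'\zeta^j$ as operators. Insert these expressions in
\[
 D^3\Psi_4=(\eth'+5\varpi)D^2\Psi_3-3\Psi_2D^2\lambda .
\]
Since $(\eth'+5\varpi)\Psi_2=\Psi_2(\eth'+2\varpi)$ as operators, the terms with $D\varpi$ cancel.

By \eqref{eq:NH}, $(\eth'+\varpi)(\eth'-\varpi)=\eth'^2$. So the term with $\sigma$, multiplied by $\zeta^4$, is
\[
 \zeta^4(\eth'+5\varpi)(\eth'+3\varpi)\eth'^2\sigma=\eth'^2\big(\zeta^4\eth'^2\sigma\big)=\zeta^2\eth'^4(\zeta^2\sigma).
\]
The last equality holds because $\eth'^2\zeta=0$: both sides are
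$\zeta^4\eth'^4\sigma+8\zeta^3(\eth'\zeta)\eth'^3\sigma+12\zeta^2(\eth'\zeta)^2\eth'^2\sigma$.

The terms with $\bar\sigma$, multiplied by $\zeta^4/3$, are
\[
 (\eth'+\varpi)(\bar\sigma\,\eth\zeta)+\zeta\big(\bar\sigma\,\eth\varpi-\varpi\,\eth\bar\sigma\big)
 =(\eth\zeta)\,\eth'\bar\sigma-(\eth'\zeta)\,\eth\bar\sigma+2(\eth'\eth\zeta)\,\bar\sigma .
\]
This is the Lie derivative of $\bar\sigma$ along $Y=(\eth\zeta)\bar m-(\eth'\zeta)m$, since $\Nd_{\bar m}Y=(\eth'\eth\zeta)\bar m$. By \eqref{eq:zeta}, $Y=\frac12\partial_\varphi$.
\end{proof}

\begin{lemma}\label{lem:P}
The operator $\Bcal E:H^s(\Sym^2_0)\to H^{s-4}(\Sym^2_0)$ is an isomorphism.
\end{lemma}
\begin{proof}
The complex bilinear form $Q(\psi_1,\psi_2)=\int\psi_1\zeta^2\eth'^4(\zeta^2\psi_2)\,d\mu_H$ is symmetric. Hence the real-linear elliptic operators $\Pcal_+$ and $\Pcal_-$ are transposes of each other for the pairing given by the real part of the integral of a product. It is enough to show that neither has a smooth kernel.

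Let $\Pcal_\pm\psi=0$. Since $Q$ is symmetric and invariant under rotations about the axis, $Q(\Lie\psi,\psi)=0$. Multiplying the equation by $\Lie\psi$ and integrating therefore gives $\int|\Lie\psi|^2d\mu_H=0$.

So $f=\eth'^2(\zeta^2\psi)$ is a function of $z$ alone, and $0=\eth'^2f=f''(z)(\eth'z)^2$. Thus $f$ is affine in $z$. Then $\eth'^2\bar f=0$ as well, and
\[
 \int|f|^2d\mu_H=\int\zeta^2\psi\,\eth'^2\bar f\,d\mu_H=0 .
\]
As $\eth'$ is injective on positive spin weight, $\psi=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:iso}}
The map $(c,G)\mapsto\tr\Ncal(c,G)\in H^{s-2}$, with $G$ of mean zero, has index zero. If $\tr\Ncal(c,G)=0$, then $c=0$ by \eqref{eq:traceN}, and $G=0$ by the maximum principle. So this map is an isomorphism. In other words,
\[
 H^{s-2}(\Sym^2)=\operatorname{ran}\Ncal\oplus H^{s-2}(\Sym^2_0).
\]
The operator $\Bcal$ is surjective by Lemma~\ref{lem:P}, and it vanishes on the first summand by \eqref{eq:BN}. Hence it is surjective on the second. There it equals $-\eth'\eth$ up to terms of lower order, by \eqref{eq:B}, so it has index zero and is also injective. Thus $\ker\Bcal=\operatorname{ran}\Ncal$.

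Since $\Bcal E$ is an isomorphism, $H^{s-2}(\Sym^2)=\ker\Bcal\oplus\operatorname{ran}E$ and $E$ is injective. So the first component of \eqref{eq:dJ} is bijective in $(k_0,c,G)$. The second is bijective in $k_1$ by Lemma~\ref{lem:P}. \qed

\section{A seed that makes the boost positive}\label{sec:sign}

\subsection{The weighted trace}
On the collar, \eqref{eq:mu} says that $D(\tr N\,d\mu_g)=(\Div\etab+|\etab|^2-K)\,d\mu_g$. Integrate this against $w$ and use \eqref{eq:traceN}. If $N(0)=0$, we obtain
\begin{equation}\label{eq:cI}
 -16\pi c=\Ical(k):=\int_0^1\Fcal\,dV,\qquad \Fcal=\int_{S^2}\big(w|\etab|^2-dw\cdot\etab-wK\big)\,d\mu_g .
\end{equation}
Note that $g$ and $\etab$, and so $\Ical$, depend only on $k$.

\begin{proposition}\label{prop:sign}
We have $\Ical(0)=0$ and $d\Ical_0=0$. There is a smooth $\Rpi$-invariant seed $k_*$ with $\int k_*\,dV=\int Vk_*\,dV=0$ such that
\[
 \Ical(\varepsilon k_*)=\varepsilon^2\Ical_2+O(\varepsilon^3),\qquad \Ical_2<0 .
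\]
\end{proposition}

\subsection{The first variation}
At $k=0$, $\Fcal$ vanishes by \eqref{eq:NH}. By \eqref{eq:first}, \eqref{eq:weight} and $\dot K=\frac12\Div\Div k$, its first variation is
\[
 \int\Big[\tfrac12(\Div k)(\partial_\varphi)-k\cdot\big(w\,\etab_H\otimes\etab_H-dw\otimes\etab_H+\tfrac12\Nd^2w\big)\Big]d\mu_H .
\]
The first term integrates to zero because $\partial_\varphi$ is Killing. In the second, the real tensor in parentheses has the $(\bar m,\bar m)$-component
\[
 (\eth'z)^2\Big(\frac{z+i}{z-i}-\frac{2z}{z-i}+1\Big)=0 .
\]
It is therefore orthogonal to the tracefree symmetric tensor $k$. Hence $d\Ical_0=0$.

\subsection{The second variation}
Let $f(V,z,\varphi)$ be smooth, with compact support in $\{0<V<1,\ |z|<\frac12\}$. Let $k_*$ be the seed $f\operatorname{diag}(-1,1)$ in the orthonormal frame along $(\partial_z,\partial_\varphi)$. For $k=\varepsilon k_*$,
\[
 g=2\phi^2\big(h^{-1}dz^2+h\,d\varphi^2\big),\qquad h=h_H\exp(\varepsilon f),\qquad \etab=p\,dz+q\,d\varphi .
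\]
For $|z|\ge\frac12$ these are the horizon data. Up to a $\varphi$-derivative, which $w$ does not see,
\[
 K\,d\mu_g=-\partial_z\big(\tfrac12h_z+h\,\partial_z\log\phi\big)\,dz\,d\varphi .
\]
We integrate by parts in $z$ and complete two squares. Up to an additive constant,
\begin{align}
 \Fcal&=\int\Big[w\big(hp^2+q^2/h\big)-2zhp+h+(zh)_z\log\phi^2\Big]dz\,d\varphi\notag\\
 &=\int\Big[wh\Big(p-\frac zw\Big)^2+\frac wh\Big(q+\frac hw\Big)^2-2q+(zh)_z\log\phi^2\Big]dz\,d\varphi .\label{eq:squares}
\end{align}
Both squares vanish at $\varepsilon=0$, by \eqref{eq:Hdata}.

We now expand in $\varepsilon$, denoting coefficients by subscripts. Since $e=\frac14\varepsilon^2f_V^2$, equation \eqref{eq:Ray} gives
\[
 \log\phi^2=\varepsilon^2\ell+O(\varepsilon^3),\qquad \ell_{VV}=-\tfrac12f_V^2,\qquad \ell(1)=\ell_V(1)=0 .
\]
As an endomorphism $\chih=\frac12\varepsilon f_V\operatorname{diag}(-1,1)$. The coordinate formula for its divergence turns \eqref{eq:tors} into
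\begin{align*}
 D(\phi^2p)&=\tfrac12\varepsilon\,\partial_z(\phi^2f_V)+\tfrac12\varepsilon\,\phi^2f_V\,\partial_z\log h+\tfrac12\phi^2\partial_z\tr\chi,\\
 D(\phi^2q)&=-\tfrac12\varepsilon\,\partial_\varphi(\phi^2f_V)+\tfrac12\varepsilon^2\phi^2f_Vf_\varphi+\tfrac12\phi^2\partial_\varphi\tr\chi .
\end{align*}
From here on $h$ stands for $h_H$. As $\tr\chi=O(\varepsilon^2)$ and $q_0=-h/w$, we find
\[
 p_1=\frac{(hf)_z}{2h},\qquad q_1=-\frac12f_\varphi,\qquad
 \oint\Big(q_2-\frac hw\,\ell\Big)d\varphi=-\frac12\int_V^1\!\!\oint f_Vf_\varphi\,d\varphi\,dV' .
\]
Insert this in \eqref{eq:squares}. The coefficient of $\ell$ is $(zh)_z-2h/w=-2$, and the cross term $ff_\varphi$ integrates to zero. So
\[
 \Fcal_2=\int\Big[\frac w{4h}\big((hf)_z^2+f_\varphi^2\big)+\frac hwf^2-2\ell+\int_V^1f_Vf_\varphi\,dV'\Big]dz\,d\varphi .
\]
Integrating over $V$, with $\int_0^1\ell\,dV=\frac12\int_0^1V^2\ell_{VV}\,dV$, we arrive at
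\begin{equation}\label{eq:I2}
 \Ical_2=\int\Big[\frac12V^2f_V^2+Vf_Vf_\varphi+\frac w{4h}f_\varphi^2+\frac w{4h}(hf)_z^2+\frac hwf^2\Big]dz\,d\varphi\,dV .
\end{equation}

\subsection{The choice of the seed}
Fix a nonzero smooth function $a(V,z)$ with compact support in $(0,1)\times(-\frac12,\frac12)$. For a large even integer $\nu$ put
\[
 f=\nu^{-2}\,\partial_V^2(a\cos\theta),\qquad \theta=\nu(\varphi-\log V).
\]
Then $k_*$ is $\Rpi$-invariant, and its two moments vanish because $f$ is a second derivative. As $\nu\to\infty$, $f$ and $f_z$ stay bounded, while
\[
 f_\varphi=\nu V^{-2}a\sin\theta+O(1),\qquad Vf_V=-f_\varphi+O(1).
\]
Hence \eqref{eq:I2} gives
\[
 \Ical_2=\pi\nu^2\int\Big(\frac w{4h}-\frac12\Big)\frac{a^2}{V^4}\,dz\,dV+O(\nu).
\]
For $|z|\le\frac12$ we have $\frac w{4h}=\frac{(1+z^2)^2}{8(1-z^2)}\le\frac{25}{96}<\frac12$. So $\Ical_2<0$ for large $\nu$, and Proposition~\ref{prop:sign} is proved. \qed

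\section{Solving the matching problem}\label{sec:matching}

\subsection{The matching equation}
For $\delta>0$ we attach the collar to the bridge by setting $V=\delta(v-3)$. This multiplies $L$ by $\delta$ and $n$ by $\delta^{-1}$. In the parameter $v$, the collar therefore starts with the intrinsic data
\[
 y(k,\delta):=(\phi,\ \delta\,\partial_V\phi,\ \etab)\big|_{V=0}
\]
and with the transversal data $(\delta^{-1}N,\delta^{-2}A)|_{V=0}$. We take the bridge of Proposition~\ref{prop:bridge} that ends at $y=y(k,\delta)$. The transversal data then agree exactly when
\begin{equation}\label{eq:match}
 \Jcal(k,c,G)-\big(\delta N_b(y),\ \delta^2A_b(y)\big)=0 .
\end{equation}
Near $v=3$ both pieces have $\gamma=g_H$ and $\kappa=0$. So, if \eqref{eq:match} holds, they form one solution of the hierarchy.

Choose $\varrho_0,\varrho_1\in C_c^\infty(0,1)$ such that $\int V^i\varrho_j\,dV$, $i,j\in\{0,1\}$, is the identity matrix. For $U=(k_0,k_1,c,G)\in\Xcal$ put
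\[
 k=\varepsilon k_*+\varrho_0k_0+\varrho_1k_1 ,
\]
and let $\Theta(U,\varepsilon,\delta)\in\Ycal$ be the left side of \eqref{eq:match}. The map $\Theta$ is defined and smooth on a full neighbourhood of the origin in $\Xcal\times\R^2$, including $\delta\le0$.

\begin{proposition}\label{prop:match}
The equation $\Theta=0$ has a solution with $\delta>0$ and $c>0$, for which $U$ is smooth on $S^2$. If the initial data are $\Rpi$-invariant, so is $U$.
\end{proposition}

\subsection{Existence}
We have $\Theta(0)=0$, and $\partial_U\Theta(0)$ is invertible by Proposition~\ref{prop:iso}. The implicit function theorem gives a locally unique smooth family of solutions $U(\varepsilon,\delta)$. By uniqueness it is invariant if the initial data are.

The moments of $k_*$ vanish, so $\partial_\varepsilon\Theta(0)=0$ by \eqref{eq:dJ}. Thus $U(\varepsilon,0)=O(\varepsilon^2)$. For $\delta=0$ the equation says that $N(0)=A(0)=0$, so \eqref{eq:cI} applies. Proposition~\ref{prop:sign} then gives
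\[
 -16\pi\,c(\varepsilon,0)=\Ical\big(\varepsilon k_*+O(\varepsilon^2)\big)=\varepsilon^2\Ical_2+O(\varepsilon^3).
\]
Fix a small $\varepsilon\ne0$, so that $c(\varepsilon,0)>0$. By continuity, $c(\varepsilon,\delta)>0$ for small $\delta>0$. We fix such a $\delta$, with both parameters small enough that $\partial_U\Theta$ is invertible at the solution $U$.

\subsection{Smoothness}
The map $\Theta$ is built from finitely many fixed smooth tensor fields: the initial and horizon data, $g_*$, the $E_j$, the interpolating paths and $k_*$. For a rotation $R\in SO(3)$, let $\Theta^R$ be built in the same way from their pull-backs by $R$. Rotations preserve $d\mu_H$, and $\Theta^R(R^*U)=R^*\Theta(U)=0$. For $R$ near the identity we identify the tracefree bundles of $g_H$ and $R^*g_H$ by projection.

The pull-back of a smooth field depends smoothly on $R$ in every Sobolev norm. Hence $\Theta^R(U')$ is jointly smooth in $(R,U')$. By the implicit function theorem, it has a unique zero near $U$, which depends smoothly on $R$. Since $R\mapsto R^*U$ is continuous in $H^s$, this zero is $R^*U$.

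So $R\mapsto R^*U$ is smooth with values in $H^s$. All iterated Lie derivatives of $U$ along rotation fields therefore lie in $H^s$, and $U$ is $C^\infty$. This proves Proposition~\ref{prop:match}. \qed

\section{From null data to a spacetime}\label{sec:spacetime}

\subsection{Continuation along the horizon}
Proposition~\ref{prop:match} gives a smooth solution of the hierarchy on $[0,v_2]$, where $v_2=3+1/\delta$. Near $v_2$ it has $\gamma=g_H$ and $\kappa=0$. Since $c>0$, Lemma~\ref{lem:cuts} and \eqref{eq:terminal} show that there it is the solution induced on the Kerr horizon by the cuts
\[
 v_K=\big(G+\delta(v-v_2)\big)/c .
\]
The right side has positive $v$-derivative. Let $v_3=v_2+1$. By Lemma~\ref{lem:join} it extends to a function with positive $v$-derivative on $[v_2,v_3]$ which equals $v+C$ near $v_3$, for a large constant $C$. We continue the solution by the data that Kerr induces on these cuts, and remove $C$ by the flow of $\xi$.

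We now have a smooth solution on $\Hcal=[0,v_3]\times S^2$. Near $v=0$ it is the given one. Near $v_3$ it is that of the cuts $\{v_K=v\}$ of the horizon, with $L=\xi$. Let $S_3$ be its last cut.

\subsection{Local existence and sphere data}
We use the following result \cite[Theorems~1 and~2]{Luk}.

\begin{theorem}[Luk]\label{thm:Luk}
Let two compact null hypersurfaces issue to the future from a common sphere. Let smooth positive definite metrics be given on their affinely parametrised cuts, agreeing on that sphere and satisfying Raychaudhuri's equation, together with a smooth torsion on that sphere. Then these data have a smooth vacuum development in a one-sided neighbourhood of the whole of each hypersurface, and it is unique in double null gauge.
\end{theorem}

To apply this to $\Hcal$, or its time reverse, we use the affine parameter which is $0$ on $S_1$ and $1$ on $S_3$.

We also use two standard facts about vacuum metrics in double null gauge \cite[Section~2]{ACR}, \cite[Section~2.1 and Appendix~A]{KU}.
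\begin{enumerate}[label=(\alph*)]
\item The sphere data \eqref{eq:x} along $\Hcal$ are determined by the solution of the hierarchy and by the values of $\Omega,\omb,\Db\omb$ on one cut. These three functions obey transport equations, and the other entries are given by \eqref{eq:dict} and the equation for $D\chih$.
\item The sphere data along $\Hcal$ determine the two-jet of the metric on $\Hcal$, in double null coordinates whose angles are constant along $\partial_u$ and along the generators of $\Hcal$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:A}}
Apply Theorem~\ref{thm:Luk} to $\Hcal$ and to a short piece of the future ingoing cone of $S_1$ in the given spacetime. We obtain a smooth vacuum spacetime $\mathcal M^+$ on the future side of $\Hcal$, which agrees with the given one near $S_1$. By uniqueness for the hierarchy, it induces our solution on $\Hcal$.

Near $\Hcal$, give $\mathcal M^+$ the double null foliation determined by our parameter $v$ on $\Hcal$ and by the given parameter $u$ on the ingoing cone. Let $x(v)$ be its sphere data on $\Hcal$. They solve all null structure and Bianchi equations, and they satisfy (i) and (iv). In the symmetric case, (iii) follows from fact~(a).

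Next consider the ingoing cone of $S_3$ in Kerr, and let $t$ be the affine parameter of $n$ along it. In double null gauge $\partial_u=2\Omega^2n$, so $\partial_ut=2\Omega^2$. By choosing the parameter $u$ on this cone, we can therefore make $\Omega$ any smooth positive function there. We choose it so that $\Omega,\omb,\Db\omb$ have the same values on $S_3$ as in $\mathcal M^+$. This parameter and the cuts $\{v_K=v\}$ determine a double null foliation of Kerr near $S_3$. By fact~(a), its sphere data equal $x(v)$ near $v_3$, which is (ii).

Finally, apply the time reverse of Theorem~\ref{thm:Luk} to $\Hcal$ and to a short piece of the past ingoing cone of $S_3$ in Kerr. This gives a smooth vacuum spacetime $\mathcal M^-$ on the past side of $\Hcal$. In the foliation determined by $v$ and the chosen $u$, its sphere data are again $x(v)$, by uniqueness for the hierarchy and fact~(a). By fact~(b), the metrics of $\mathcal M^+$ and $\mathcal M^-$ have the same two-jet along $\Hcal$. Together they form the required $C^2$ vacuum metric. \qed

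\begin{thebibliography}{99}
\bibitem{AAB} S.~Aksteiner, L.~Andersson and T.~B\"ackdahl, \emph{New identities for linearized gravity on the Kerr spacetime}, arXiv:1601.06084.
\bibitem{Ang} S.~B.~Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.
\bibitem{ACR} S.~Aretakis, S.~Czimek and I.~Rodnianski, \emph{The characteristic gluing problem for the Einstein vacuum equations. Linear and non-linear analysis}, arXiv:2107.02449.
\bibitem{BH} J.~Bardeen and G.~T.~Horowitz, \emph{Extreme Kerr throat geometry: a vacuum analog of $AdS_2\times S^2$}, Phys. Rev. D \textbf{60} (1999), 104030.
\bibitem{BE} M.~Berger and D.~Ebin, \emph{Some decompositions of the space of symmetric tensors on a Riemannian manifold}, J. Differential Geom. \textbf{3} (1969), 379--392.
\bibitem{Chr} D.~Christodoulou, \emph{The formation of black holes in general relativity}, European Mathematical Society, 2009.
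\bibitem{CGRS} J.~R.~V.~Crump, M.~Gadioux, H.~S.~Reall and J.~E.~Santos, \emph{Violation of the third law of black hole mechanics in vacuum gravity}, arXiv:2601.20955.
\bibitem{Cz} S.~Czimek, \emph{Characteristic gluing to extremal Kerr horizons and the third law of black hole thermodynamics in vacuum}, arXiv:2610.35836.
\bibitem{CR} S.~Czimek and I.~Rodnianski, \emph{Obstruction-free gluing for the Einstein equations}, arXiv:2210.09663.
\bibitem{DL} M.~Dunajski and J.~Lucietti, \emph{Intrinsic rigidity of extremal horizons}, arXiv:2306.17512.
\bibitem{EM} D.~G.~Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.
\bibitem{KU22} C.~Kehle and R.~Unger, \emph{Gravitational collapse to extremal black holes and the third law of black hole thermodynamics}, arXiv:2211.15742.
\bibitem{KU} C.~Kehle and R.~Unger, \emph{Event horizon gluing and black hole formation in vacuum: the very slowly rotating case}, arXiv:2304.08455.
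\bibitem{Lee} J.~Lee, \emph{A sharp threshold for extremal characteristic gluing}, arXiv:2612.41294.
\bibitem{Luk} J.~Luk, \emph{On the local existence for the characteristic initial value problem in general relativity}, Int. Math. Res. Not. (2012), no.~20, 4625--4678; arXiv:1107.0898.
\bibitem{Moser} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.
\bibitem{NP} E.~Newman and R.~Penrose, \emph{An approach to gravitational radiation by a method of spin coefficients}, J. Math. Phys. \textbf{3} (1962), 566--578.
\bibitem{TP} S.~A.~Teukolsky and W.~H.~Press, \emph{Perturbations of a rotating black hole. III}, Astrophys. J. \textbf{193} (1974), 443--461.
\bibitem{Wald} R.~M.~Wald, \emph{On perturbations of a Kerr black hole}, J. Math. Phys. \textbf{14} (1973), 1453--1461.
\end{thebibliography}

\end{document}
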